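# Cutoff profile of circular Dyson Brownian motion and of Brownian motion on compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total variation distance to equilibrium of Dyson's Brownian motion on the circle, for every $\beta>0$ and every starting configuration, up to an error that vanishes when the number of particles and the time are large. It is the distance between two unit Gaussians whose separation is given by a smoothed logarithmic energy of the starting configuration. This decides which starting points have a cutoff, at what time, and with what shape. The proof rests on Jack polynomials, following Jiang's analysis of the Ewens Metropolis chain. We also find the cutoff profile of Brownian motion on all irreducible simply connected compact symmetric spaces of large rank, which sharpens Méliot's cutoff theorem.

## 1. Introduction

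The conjugacy classes of the unitary group $U(N)$ are the unordered $N$-tuples of points on the unit circle. Under Haar measure the tuple has density proportional to the squared modulus of the Vandermonde determinant. Replacing the exponent $2$ by any $\beta>0$ gives the circular $\beta$-ensemble, which is to $U(N)$ what the Ewens measure is to the symmetric group. Dyson [7] introduced a diffusion that is reversible for this law. For $\beta=2$ it is the motion of the eigenvalues of Brownian motion on $U(N)$.

For general $\beta$ there is no group, and Jack polynomials [14, 22] take the place of characters. Hanlon [10] and Diaconis and Hanlon [6] observed that the operator they diagonalize splits and joins the parts of a power sum, and so defines a Metropolis chain for the Ewens measure. Jiang [13] turned this into a cutoff theorem: the Jack expansion bounds the $L^2$ distance, and the first nontrivial eigenfunction gives the matching lower bound. The same operator, read in the variables of the polynomials rather than on their indices, generates Dyson's diffusion. We use it in that way.

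Much is known about the existence of cutoff for such diffusions. After work of Saloff-Coste [19], Méliot [16] proved it for Brownian motion on the classical compact symmetric spaces. Boursier, Chafaï and Labbé [2] proved it for Dyson's process on the line, and Chan-Ashing [4] for the Jacobi analogue. Salez [18] showed that a nonnegatively curved diffusion has cutoff once its mixing time is much larger than its relaxation time.

The shape of the transition, called the profile, is a finer question. Teyssier [23] found it for random transpositions by truncating the eigenfunction expansion, a method extended in [17]. Profiles have been computed for Brownian motions on free quantum groups [8, 5]. For the classical groups a Gaussian shape is the expected answer, since the trace is asymptotically normal. To our knowledge it has not been proved, even for $U(N)$.

In this paper we prove it, and for Dyson's motion we treat all $\beta>0$ and all starting points at once. The difficulty is that some starting points mix long before the worst one, so worst-case bounds on eigenfunctions are useless. We first show that the process soon comes close to an equally spaced configuration. From there a Harnack inequality removes the Jack polynomials of high degree. The exact norms of the remaining ones show that they behave like Hermite polynomials.

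In the Appendix we treat the compact symmetric spaces, which involve the other classical root systems. There the high part of the spectrum is controlled by a short comparison with symmetric powers.

## 2. Dyson Brownian motion starting at an arbitrary configuration

Fix $\beta>0$ and put $\alpha=2/\beta$. On $\mathbb A=\{x\in\mathbb R^N:x_1\le\dots\le x_N\le x_1+2\pi\}$ consider

$$dX_j=\sqrt{\frac{2\alpha}{N}}\,dB_j+\frac1N\sum_{l\ne j}\cot\frac{X_j-X_l}{2}\,dt. \tag{2.1}$$

For every $\beta>0$ and every starting point in $\mathbb A$, this equation has a unique strong solution with values in $\mathbb A$ [3]. We observe only the unordered configuration $\{e^{iX_j}\}$. Its reversible law $\pi$ has density proportional to $\prod_{j<l}|e^{ix_j}-e^{ix_l}|^\beta$. Write $\mathsf d(x,t)$ for the total variation distance between $\pi$ and the law of the configuration at time $t$, started from $x$.

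*Warning.* Our $\alpha$ is the Jack parameter, which is called $\theta$ in [13].

Let $p_k(x)=\sum_je^{ikx_j}$. For $0<r<1$ define

$$F_r(x)=\sum_{k\ge1}\frac{r^{2k}}k|p_k(x)|^2=-\sum_{j,l}\log\big|1-r^2e^{i(x_j-x_l)}\big|,$$

and put $F_r=\infty$ for $r\ge1$. Set

$$a(x,t)=\big(\beta F_{e^{-t}}(x)\big)^{1/2},\qquad \Psi(a)=\|\mathcal N(a,1)-\mathcal N(0,1)\|_{\rm TV}=\operatorname{erf}\Big(\frac a{2\sqrt2}\Big).$$

**Theorem 2.1.** *For every $\beta>0$ and $\varepsilon>0$ there are $N_0$ and $t_0$ such that*

$$\big|\mathsf d(x,t)-\Psi(a(x,t))\big|\le\varepsilon\qquad\text{for all }N\ge N_0,\ t\ge t_0,\ x\in\mathbb A.$$

Let $t_{\rm mix}(\varepsilon)$ be the first time at which $\mathsf d(x,\cdot)\le\varepsilon$. A sequence of starting points has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1/2)\to1$ for every $\varepsilon\in(0,1)$.

**Corollary 2.2.** *Let $T(x)=\max_{k\ge1}k^{-1}\log|p_k(x)|$.*

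1. *A sequence of starting points $x^{(N)}$ has cutoff if and only if $T(x^{(N)})\to\infty$. In that case $t_{\rm mix}(\varepsilon)=T(x^{(N)})+O_\varepsilon(1)$.*
2. *For every real $c$, $\ \sup_x\mathsf d(x,\log N+c)\to\Psi(\sqrt\beta\,e^{-c})$. The same limit holds when all particles start at one point.*

**Theorem 2.3.** *Let $\mathcal M$ run through a sequence of irreducible simply connected symmetric spaces of compact type whose rank tends to infinity. Scale the Laplacian $\Delta$ to have spectral gap $1$, and let $D$ be the multiplicity of that eigenvalue. Start the diffusion generated by $\Delta$ at any point. For every real $c$, its total variation distance to the uniform measure at time $\frac12\log D+c$ converges to $\Psi(e^{-c})$.*

*The same holds for $SO(N)$ and for unoriented real Grassmannians whose rank tends to infinity.*

**Remark.** (1) Start with $k$ equal clusters at the $k$th roots of unity, with $k$ fixed. The distance at time $k^{-1}\log N+c$ tends to $\Psi(\sqrt{\beta/k}\,e^{-kc})$.

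(2) Start with independent uniform points. Given the start, the distance at time $\frac12\log N+c$ converges in law to $\Psi(\sqrt{\beta\mathsf e}\,e^{-c})$, where $\mathsf e$ is a standard exponential variable. Equally spaced points mix in bounded time, without cutoff.

(3) Brownian motion on $U(N)$ started at the identity has a conjugation invariant law. So Corollary 2.2(2) with $\beta=2$ gives its profile.

(4) We do not treat symmetric spaces of bounded rank, nor $\beta$ depending on $N$.

Sections 3 to 6 prove Theorem 2.1 and Corollary 2.2. There $C$ denotes a constant depending only on $\beta$, unless stated otherwise. Theorem 2.3 is proved independently in the Appendix.

## 3. Preliminaries on $L^2$ bounds

The generator of (2.1) is

$$\mathcal L=\frac\alpha N\sum_j\partial_{x_j}^2+\frac1N\sum_{j\ne l}\cot\frac{x_j-x_l}2\,\partial_{x_j}.$$

It satisfies $\mathcal L(fg)=f\mathcal Lg+g\mathcal Lf+2\mathcal C(f,g)$, where $\mathcal C(f,g)=\frac\alpha N\nabla f\cdot\nabla g$.

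By a *polynomial* we mean a symmetric trigonometric polynomial. As recalled in Section 4, the polynomials have a basis $(f_\lambda)$ that is orthonormal in $L^2(\pi)$ and satisfies $\mathcal Lf_\lambda=-E_\lambda f_\lambda$. Itô's formula gives $\mathbb E_yf(X_u)=e^{u\mathcal L}f(y)$ for every polynomial $f$. Hence the law at time $u$ from $y$ has a density $h$ with

$$\|h\|_\pi^2=\sum_\lambda e^{-2uE_\lambda}|f_\lambda(y)|^2, \tag{3.1}$$

whenever the sum is finite. We bound (3.1) in terms of

$$W(y)=\sum_{k\ge1}\frac{|p_k(y)|^2}{k^2}.$$

**Lemma 3.1.** *Every configuration has a representative $y\in\mathbb A$ with*

$$N\sum_j(y_j-2\pi j/N)^2\le2W(y)+4\pi^2. \tag{3.2}$$

*Moreover, for every $K\ge1$,*

$$W\le C\Big(\sum_{k\le K}\frac{|p_k|^2}{k^2}+\frac{N^2}{K^2}\Big). \tag{3.3}$$

*Proof.* Let $S$ be the periodic function of mean zero that has slope $-N$ and jumps by $2\pi$ at each $y_j$. Its $k$th Fourier coefficient has modulus $|p_k|/|k|$, so $\|S\|_2^2=2W$ for normalized Lebesgue measure. Integrating $S$ and $S^2$ between consecutive jumps gives Watson's identity [25]:

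$$2W=N\sum_j(y_j-2\pi j/N-c)^2+\pi^2/3,$$

where $c$ is the average of the numbers $y_j-2\pi j/N$. A cyclic relabeling changes $c$ by $2\pi/N$, so we may take $0\le c<2\pi/N$. This proves (3.2).

Let $S^+(\varphi)$ and $S^-(\varphi)$ be the averages of $S$ over $[\varphi,\varphi+\eta]$ and $[\varphi-\eta,\varphi]$. Since $S(\varphi)+N\varphi$ is nondecreasing,

$$S^--N\eta/2\le S\le S^++N\eta/2.$$

Averaging multiplies the $k$th Fourier coefficient by a number of modulus at most $\min(1,2/(\eta|k|))$. Writing $S_K$ for the part of $S$ with $|k|\le K$, we get

$$\|S\|_2\le2\|S_K\|_2+\frac4{\eta K}\|S\|_2+\frac{N\eta}2.$$

Take $\eta=8/K$. ∎

**Lemma 3.2.** *For all $y$ and $w$,*

$$\pi(W\le w)\sum_\lambda e^{-2E_\lambda}|f_\lambda(y)|^2\le\exp\big(C(W(y)+w+1)\big).$$

*Proof.* We use Wang's argument for the Harnack inequality [24]. The drift in (2.1) is minus the gradient of a convex function on $\mathbb A$. So the distance between two solutions driven by the same noise does not increase. Consequently $|\nabla e^{s\mathcal L}g|\le\mathbb E_\cdot|\nabla g|(X_s)$ for every polynomial $g$.

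Let $f$ be a real polynomial and $y,y'\in\mathbb A$. Put $g_s=e^{(1-s)\mathcal L}f$, $y_s=y+s(y'-y)$ and $\psi(s)=e^{s\mathcal L}(g_s^2)(y_s)$. Then

$$\psi'(s)\ge\mathbb E_{y_s}\Big[\frac{2\alpha}N|\nabla g_s|^2-2|y-y'|\,|g_s|\,|\nabla g_s|\Big](X_s)\ge-\frac{N|y-y'|^2}{2\alpha}\psi(s).$$

Hence

$$(e^{\mathcal L}f(y))^2\le e^{\mathcal L}(f^2)(y')\,\exp\big(N|y-y'|^2/(2\alpha)\big).$$

Choose both representatives as in (3.2), and integrate in $y'$ over $\{W\le w\}$ with respect to $\pi$. Then take the supremum over $f$ with $\|f\|_\pi=1$. ∎

## 4. Results from the theory of Jack polynomials

We first record the action of $\mathcal L$ on power sums. For $k\ge1$, the identity

$$\sum_{j<l}\frac{z_j+z_l}{z_j-z_l}(z_j^k-z_l^k)=(N-k)p_k+\sum_{l=1}^{k-1}p_lp_{k-l},\qquad z_j=e^{ix_j},$$

gives

$$\mathcal Lp_k=-kp_k-\frac kN\Big[(\alpha-1)kp_k+\sum_{l=1}^{k-1}p_lp_{k-l}\Big]. \tag{4.1}$$

Also, for all integers $k,l$,

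$$\mathcal C(p_k,p_l)=-\frac{\alpha kl}Np_{k+l},\qquad p_0=N,\quad p_{-k}=\overline{p_k}. \tag{4.2}$$

These are the splitting, holding and joining terms of the chain in [13].

We use the following facts from [14, Chapter VI, Section 10] and [22, Theorem 3.1]. Let $\lambda$ range over nonincreasing vectors in $\mathbb Z^N$, and let $M_\lambda$ be the monomial symmetric functions.

**(J1)** The Jack polynomial $P_\lambda$ equals $M_\lambda$ plus a combination of monomials that are lower in the dominance order. The $P_\lambda$ are orthogonal in $L^2(\pi)$, and adding an integer $m$ to all parts multiplies $P_\lambda$ by $e^{im\sum_jx_j}$. We have $\mathcal LP_\lambda=-E_\lambda P_\lambda$, where

$$E_\lambda=\frac1N\Big(\alpha\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)\Big).$$

This is strictly increasing in the dominance order.

**(J2)** With $\theta=1/\alpha$ and $\rho(s)=\dfrac{\Gamma(s+\theta)\Gamma(s+1-\theta)}{\Gamma(s)\Gamma(s+1)}$,

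$$\|P_\lambda\|_\pi^2=\prod_{i<j}\frac{\rho(\lambda_i-\lambda_j+\theta(j-i))}{\rho(\theta(j-i))}.$$

**(J3)** For a partition $\mu$, $P_\mu$ is a polynomial in $p_1,p_2,\dots$ that does not depend on $N$. Let $\langle\cdot,\cdot\rangle_0$ be the $L^2$ product for which the $p_k$, $k\ge1$, are independent standard complex Gaussians scaled to have $\mathbb E|p_k|^2=\alpha k$. The $P_\mu$ are orthogonal for this product, and

$$\|P_\mu\|_\pi^2=\|P_\mu\|_0^2\prod_{(i,j)\in\mu}\frac{N+\alpha(j-1)-(i-1)}{N+\alpha j-i}.$$

**Definition.** We fix the following notation.

1. $n=\lfloor N^{1/20}\rfloor$ and $f_\lambda=P_\lambda/\|P_\lambda\|_\pi$.
2. $m(\lambda)=\lambda_{\lceil N/2\rceil}$ and $\deg\lambda=\sum_i|\lambda_i-m(\lambda)|$.
3. For partitions with $|\mu|+|\nu|\le n$, we write $[\mu,\nu]=(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1)$. For large $N$ these are exactly the $\lambda$ with $m(\lambda)=0$ and $\deg\lambda\le n$.
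4. Give $p_k$ degree $|k|$. Let $\mathcal V^{(d)}$ be the space of polynomials of degree at most $d$ in the variables $p_k$, $k\ne0$, and put $\mathcal V=\mathcal V^{(n)}$.

**Lemma 4.1.** *We have $E_\lambda\ge\frac12\deg\lambda$. For large $N$, $d=|\mu|+|\nu|\le n$ and $m\in\mathbb Z$,*

$$E_{[\mu,\nu]}=E_\mu+E_\nu=d+O(n^2/N),\qquad E_{[\mu,\nu]+m}\ge E_{[\mu,\nu]}+\alpha m^2/2.$$

*Proof.* A median minimizes the sum of absolute deviations, so $\sum_{i,j}|\lambda_i-\lambda_j|\ge N\deg\lambda$. This gives the first claim. The second follows from $\sum_{i<j}(\lambda_i-\lambda_j)=\sum_i(N+1-2i)\lambda_i$. For the third, adding $m$ increases $E$ by $\alpha m^2+2\alpha m(|\mu|-|\nu|)/N$. ∎

The polynomials $P_{[\mu,\nu]}$ are studied in depth by Sergeev and Veselov [20]. We need only the following.

**Lemma 4.2.** *Let $N$ be large and $d\le n$. Distinct elements of $\mathcal V^{(d)}$ define distinct functions of $x$, and the $P_{[\mu,\nu]}$ with $|\mu|+|\nu|\le d$ form a basis of $\mathcal V^{(d)}$. If $|\mu|+|\nu|=d$, then*

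$$P_{[\mu,\nu]}-P_\mu\overline{P_\nu}\in\mathcal V^{(d-1)},\qquad\|P_{[\mu,\nu]}\|_\pi^2=\big(1+O(n^2/N)\big)\|P_\mu\|_0^2\|P_\nu\|_0^2 .$$

*Proof.* The product $M_\mu\overline{M_\nu}$ equals $M_{[\mu,\nu]}$ plus monomials with smaller $\sum_i|\lambda_i|$. So $\mathcal V^{(d)}$ maps bijectively onto the span of the $M_\lambda$ with $\sum_i|\lambda_i|\le d$. Going down in the dominance order does not increase $\sum_i|\lambda_i|$. The statement about the basis now follows from (J1).

By (4.2), $\mathcal C(P_\mu,\overline{P_\nu})\in\mathcal V^{(d-1)}$. Hence, in the quotient $\mathcal V^{(d)}/\mathcal V^{(d-1)}$, the difference $P_{[\mu,\nu]}-P_\mu\overline{P_\nu}$ is annihilated by $\mathcal L+E_{[\mu,\nu]}$. In that quotient it is also a combination of $P_\lambda$ with $\lambda$ strictly below $[\mu,\nu]$. These have $E_\lambda<E_{[\mu,\nu]}$, so the difference vanishes.

By (J2),

$$\frac{\|P_{[\mu,\nu]}\|_\pi^2}{\|P_\mu\|_\pi^2\|P_\nu\|_\pi^2}=\prod_{i\le\ell(\mu),\,j\le\ell(\nu)}\frac{\rho(s_{ij}+\mu_i+\nu_j)\rho(s_{ij})}{\rho(s_{ij}+\mu_i)\rho(s_{ij}+\nu_j)},\qquad s_{ij}=\theta(N+1-i-j).$$

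Since $\rho(s)=1+O(1/s)$, this is $1+O(n^2/N)$. Finally, the product in (J3) is $1+O(n/N)$. ∎

Write $\partial_k=\partial/\partial p_k$, and let

$$L_0=\sum_{k\ne0}\big(-|k|p_k\partial_k+\alpha k^2\partial_k\partial_{-k}\big).$$

This generates independent complex Ornstein–Uhlenbeck processes, the $k$th relaxing at rate $k$. Their stationary law is the Gaussian law in (J3).

That this process describes the equilibrium fluctuations of (2.1) goes back to Spohn [21], and moments of traces were compared with Gaussian moments through (J3) in [12]. We need a version that is uniform in degrees up to a power of $N$.

**Proposition 4.3.** *Let $\epsilon_N=n^8/N$, and let $N$ be large.*

1. *For $f,g\in\mathcal V$, $\ |\langle f,g\rangle_\pi-\langle f,g\rangle_0|\le C\epsilon_N\|f\|_0\|g\|_0$.*
2. *For fixed $u>0$ and each $f\in\mathcal V$, there is $f'\in\mathcal V$ with $e^{u\mathcal L}f=e^{uL_0}f'$ and $\|f'-f\|_0\le C_u\epsilon_N\|f\|_0$.*

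*Proof.* Operator norms in this proof refer to $\|\cdot\|_0$. Let $\mathcal V_d$ be the orthogonal complement of $\mathcal V^{(d-1)}$ in $\mathcal V^{(d)}$. It is spanned by products of Hermite polynomials, and $L_0=-d$ on it.

Let $Q_{\mu\nu}$ be the projection of $P_\mu\overline{P_\nu}$ on $\mathcal V_{|\mu|+|\nu|}$, that is, the Wick product. By (J3), the $Q_{\mu\nu}$ form an orthogonal basis of $\mathcal V$, with $\|Q_{\mu\nu}\|_0=\|P_\mu\|_0\|P_\nu\|_0$.

By (4.1) and (4.2), $\mathcal L=L_0+R$. Here $NR$ is a sum of $O(n^2)$ operators of the following kinds, none of which raises the degree:

- $p_k\partial_k$, with coefficient $O(n^2)$;
- $p_lp_{k-l}\partial_k$, with coefficient $O(n)$;
- $p_{k+l}\partial_k\partial_l$, with coefficient $O(n^2)$.

The Hermite recursions give $\|\partial_kf\|_0\le C\sqrt n\,\|f\|_0$ and $\|p_kf\|_0\le Cn\|f\|_0$ for $f\in\mathcal V$ and $1\le|k|\le n$. Therefore $\|R\|\le Cn^6/N$ on $\mathcal V$.

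Define $U$ by $UQ_{\mu\nu}=P_{[\mu,\nu]}$. By Lemma 4.2, $U=I+Y$, where $Y$ strictly lowers the degree. By Lemma 4.1, $\mathcal LU=U(L_0+R')$, where $R'$ is diagonal in the basis $Q_{\mu\nu}$ and $\|R'\|\le Cn^2/N$. Thus

$$L_0Y-YL_0=UR'-RU.$$

Let $Y_{d'd}$ be the block of $Y$ from $\mathcal V_d$ to $\mathcal V_{d'}$, where $d'<d$. The corresponding block of the left side is $(d-d')Y_{d'd}$. Summing over blocks gives $\sum\|Y_{d'd}\|\le C\epsilon_N(1+\|Y\|)$. As $\epsilon_N\to0$, we conclude that

$$\sum_{d'<d}\|Y_{d'd}\|\le C\epsilon_N. \tag{4.3}$$

Orthogonality of the Jack polynomials and Lemma 4.2 give $\|Uf\|_\pi^2=(1+O(n^2/N))\|f\|_0^2$. Together with (4.3) and polarization, this proves (1).

For (2), write

$$e^{u\mathcal L}=Ue^{uL_0}e^{uR'}U^{-1}=e^{uL_0}\big(I+e^{-uL_0}Ye^{uL_0}\big)e^{uR'}U^{-1}.$$

The blocks of $e^{-uL_0}Ye^{uL_0}$ are $e^{-u(d-d')}Y_{d'd}$, so its norm is at most $C\epsilon_N$ by (4.3). The last two factors are also $I+O_u(\epsilon_N)$. ∎

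## 5. Upper bounds on the Fourier modes

Put $\gamma=1/100$. The next lemma follows $F_r$ along a moving radius, in the spirit of the method of characteristics; see, for instance, [1].

**Lemma 5.1.** *Let $N$ be large, $0\le s\le3\log N$ and $0<r\le\exp(-N^{\gamma-1})$. For every $x$,*

$$\mathbb E_xF_r(X_s)\le F_{re^{5-s}}(x)+\frac C{1-r}.$$

*Proof.* Let $g(w)=\sum_{k\ge1}r^kp_kw^k$ for $|w|=1$, and let $\oint$ denote the average over this circle. Put $G=\oint|g|^2=\sum_kr^{2k}|p_k|^2$. By (4.1) and (4.2),

$$\mathcal LF_r=-2G-\frac2N\oint|g|^2\operatorname{Re}g-\frac{2(\alpha-1)}N\sum_kkr^{2k}|p_k|^2+2\alpha\sum_kkr^{2k}.$$

The cubic term is controlled for every configuration, because

$$\operatorname{Re}g(w)=\sum_j\operatorname{Re}\frac{rwe^{ix_j}}{1-rwe^{ix_j}}\ge-\frac{Nr}{1+r}.$$

Let $\delta=1/(3\log N)$, and use $|p_k|\le N$ for $k>\delta N$. We obtain

$$\mathcal LF_r\le-2\Big(\frac1{1+r}-\delta\Big)G+2N\sum_{k>\delta N}kr^{2k}+2\alpha\sum_kkr^{2k}. \tag{5.1}$$

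Define $r(\tau)$ on $[0,s]$ by

$$r(s)=r,\qquad(\log r(\tau))'=\frac1{1+r(\tau)}-\delta.$$

Since $r\,\partial_rF_r=2G$, the first term of (5.1) cancels in the derivative of $\mathbb E_xF_{r(\tau)}(X_\tau)$. Also $(\log r(\tau))'\ge1/4$, so $\int_0^skr(\tau)^{2k}d\tau\le2r^{2k}$. Hence

$$\mathbb E_xF_r(X_s)\le F_{r(0)}(x)+\frac{4Nr^{2\delta N}+4\alpha}{1-r}.$$

Here $Nr^{2\delta N}\le N\exp(-2\delta N^\gamma)\le1$. Finally $\int_0^sr(\tau)\,d\tau\le4$, so

$$\log r(0)\le\log r-s+\delta s+4\le\log r-s+5.\qquad∎$$

Consider the vector

$$v(y,u)=\Big(\sqrt{\beta/k}\;e^{-ku}p_k(y)\Big)_{k\ge1}\in\ell^2(\mathbb C).$$

Its norm is $|v(y,u)|=a(y,u)$.

**Lemma 5.2.** *For large $N$, $\pi(W\le N^{3\gamma})\ge1/2$.*

*Fix $A>0$ and $u\ge2$. Suppose $N\to\infty$ and $t\to\infty$, with $t\le2\log N$ and $a(x,t)\le A$. Put $s=t-u$. Then*

$$\mathbb P_x\big(W(X_s)>N^{3\gamma}\big)\to0,\qquad\mathbb E_x\big|v(X_s,u)-v(x,t)\big|\le2e^{-u}+o(1).$$

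*Proof.* Let $b=u+5$. Split the sum defining $F_{e^{b-t}}(x)$ at $k=2t^{-1}\log N$. The small $k$ contribute at most $N^{4b/t}A^2/\beta$. If $t\ge2b$, the large $k$ contribute at most $2$, since $|p_k|\le N$. So eventually

$$F_{e^{b-t}}(x)\le N^\gamma. \tag{5.2}$$

Let $K$ be the power of $2$ in $(N^{1-\gamma}/2,N^{1-\gamma}]$. Summing over powers of two $L\le K$, Lemma 5.1 and (5.2) give

$$\mathbb E_x\sum_{k\le K}\frac{|p_k(X_s)|^2}{k^2}\le C\sum_L\frac{\mathbb E_xF_{e^{-1/L}}(X_s)}L\le C\sum_L\frac{N^\gamma+L}L\le CN^\gamma .$$

By (3.3), $\mathbb E_xW(X_s)\le CN^{2\gamma}$. Markov's inequality gives the first limit.

For $s=2\log N$ we have $F_{e^{5-s}}\le1$ at every starting point, so the same computation applies. Starting from $\pi$ then gives the claim about $\pi$.

For the last assertion, apply Itô's formula and (4.1) to $e^{-k(t-\tau)}p_k(X_\tau)$ on $[0,s]$. By (4.2), the martingale part has second moment

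$$\int_0^s2\alpha k^2e^{-2k(t-\tau)}d\tau\le\alpha ke^{-2ku}.$$

Its contribution to the expected norm is at most $(2\sum_ke^{-2ku})^{1/2}\le2e^{-u}$.

For the drift, bound the $\ell^2$ norm by the $\ell^1$ norm. Its contribution is at most

$$\frac CN\int_0^s\mathbb E_x(Z_\tau+Z_\tau^2)\,d\tau,\qquad Z_\tau=\sum_kk^{3/2}e^{-k(t-\tau)}|p_k(X_\tau)|.$$

By Cauchy–Schwarz, $Z_\tau^2\le CF_{e^{1-(t-\tau)}}(X_\tau)$. By Lemma 5.1 and (5.2), the expectation of this is at most $CN^\gamma$. The drift therefore contributes $O(N^{\gamma-1}\log N)$. ∎

## 6. Matching bounds on the distance

*Proof of Theorem 2.1.* It suffices to prove the following claim.

> If $N\to\infty$, $t\to\infty$, $t\le2\log N$ and $a(x,t)\to a<\infty$, then $\mathsf d(x,t)\to\Psi(a)$.

Indeed, both $\mathsf d(x,\cdot)$ and $a(x,\cdot)$ are nonincreasing, and $a(x,2\log N)=O(1/N)$ uniformly in $x$. This handles $t>2\log N$. If $a(x,t)\to\infty$, fix $A$ and choose $t'\in[t,2\log N]$ with $a(x,t')=A$. The claim gives $\liminf\mathsf d(x,t)\ge\Psi(A)$, and we let $A\to\infty$. Every sequence has a subsequence falling under one of these cases.

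We prove the claim. Let $A=a+1$; constants may now depend on $A$. Fix $u\ge2$ and an integer $J$. The terms $o(1)$ below refer to fixed $u$ and $J$.

**The approximating density.** Let $v^*$ be $v(x,t)$ with the coordinates $k>\log N$ set to zero, and put $a^*=|v^*|$. Since $|p_k|\le N$ and $t\to\infty$, we have $|v^*-v(x,t)|\to0$. In particular $a^*\to a$.

Put $\zeta_k=\sqrt{\beta/k}\,p_k$. Under the Gaussian law of (J3), the real and imaginary parts of the $\zeta_k$ are independent standard normals. Let

$$\xi=\operatorname{Re}\sum_k\overline{v^*_k}\,\zeta_k/a^*,$$

taking $\xi=\operatorname{Re}\zeta_1$ if $a^*=0$. With $\mathrm{He}_j$ the monic Hermite polynomials, set

$$g=e^{a^*\xi-(a^*)^2/2},\qquad q=\sum_{j\le J}\frac{(a^*)^j}{j!}\mathrm{He}_j(\xi).$$

Then

$$\|g-q\|_0\le\eta_J:=\Big(\sum_{j>J}A^{2j}/j!\Big)^{1/2}.$$

Every fixed power of $\xi$ has degree $O(\log N)$, and so lies in $\mathcal V$ for large $N$. By Proposition 4.3(1), the moments of $\xi$ under $\pi$ converge to those of a standard normal. Since $\frac12\mathbb E|e^{aZ-a^2/2}-1|=\Psi(a)$ for standard normal $Z$, it follows that

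$$\Big|\tfrac12\|q-1\|_{L^1(\pi)}-\Psi(a)\Big|\le\eta_J+o(1). \tag{6.1}$$

**Good configurations.** Call $y$ *good* if

$$W(y)\le N^{3\gamma}\quad\text{and}\quad|v(y,u)-v(x,t)|\le e^{-u/2}.$$

By Lemma 5.2, $X_{t-u}$ is good except with probability $2e^{-u/2}+o(1)$.

Fix a good $y$, and let $h$ be the density at time $u$ from $y$. It exists by Lemma 3.2. Split its Jack expansion as $h=h_0+h_1+h_2$, where

- $h_0$ contains the $\lambda$ with $\deg\lambda\le n$ and $m(\lambda)=0$;
- $h_1$ contains those with $\deg\lambda\le n$ and $m(\lambda)\ne0$;
- $h_2$ contains those with $\deg\lambda>n$.

All estimates below are uniform in good $y$.

**The part $h_2$.** Here $E_\lambda\ge n/2$ by Lemma 4.1. Lemmas 3.2 and 5.2 give

$$\|h_2\|_\pi^2\le e^{-(u-1)n}\sum_\lambda e^{-2E_\lambda}|f_\lambda(y)|^2\le2\exp(CN^{3\gamma}-n)\to0,$$

because $3\gamma<1/20$.

**The part $h_0$.** Let $H$ be the density of the Ornstein–Uhlenbeck process generated by $L_0$ at time $u$, relative to its stationary law. We start it from $(p_k(y))$ and keep the coordinates $k\le n$.

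Under this law $\zeta_k$ has mean $v'_k=v(y,u)_k$, and each of its two real coordinates has variance $1-e^{-2ku}$. Gaussian integration gives

$$\|H\|_0^2=\prod_{k\le n}\frac{\exp\big(|v'_k|^2/(1+e^{-2ku})\big)}{1-e^{-4ku}},\qquad\|g\|_0^2=e^{|v^*|^2},$$

$$\langle H,g\rangle_0=\exp\Big(\operatorname{Re}\sum_kv'_k\overline{v^*_k}-\tfrac12\sum_ke^{-2ku}|v^*_k|^2\Big).$$

Since $|v'-v^*|\le e^{-u/2}+o(1)$, these formulas yield $\|H-g\|_0\le Ce^{-u/4}+o(1)$. In particular $\|H\|_0\le C$.

For $f\in\mathcal V$, Proposition 4.3(2) gives

$$\langle f,h_0\rangle_\pi=e^{u\mathcal L}f(y)=e^{uL_0}f'(y)=\langle f',H\rangle_0 .$$

Using both parts of that proposition,

$$|\langle f,h_0-q\rangle_\pi|\le\big(\|H-q\|_0+o(1)\big)\|f\|_0 .$$

Take $f=h_0-q$, which lies in $\mathcal V$ by Lemma 4.2. We get

$$\|h_0-q\|_\pi\le Ce^{-u/4}+2\eta_J+o(1).$$

In particular $\|h_0\|_\pi\le C$.

**The part $h_1$.** Adding $m$ to $\lambda$ does not change $|f_\lambda(y)|$. By Lemma 4.1,

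$$\|h_1\|_\pi^2\le\|h_0\|_\pi^2\sum_{m\ne0}e^{-\alpha um^2}\le Ce^{-\alpha u}.$$

**Conclusion.** For every good $y$ we have shown

$$\|h-q\|_\pi\le C(e^{-u/4}+e^{-\alpha u/2}+\eta_J)+o(1).$$

Average over $y=X_{t-u}$ using the Markov property. The configurations that are not good change the $L^1$ bound by at most $Ce^{-u/2}+o(1)$. With (6.1) this gives

$$\limsup\big|\mathsf d(x,t)-\Psi(a)\big|\le C(e^{-u/4}+e^{-\alpha u/2}+\eta_J).$$

Let $u$ and $J$ tend to infinity. ∎

*Proof of Corollary 2.2.* The maximum defining $T=T(x)$ is attained, since $|p_k|\le N$ and $\limsup_k|p_k|=N$. For $1\le c<T$, the definition of $T$ gives

$$a(x,T+c)^2\le\beta\sum_k\frac{e^{-2kc}}k,\qquad a(x,T-c)^2\ge\beta\min_k\frac{e^{2kc}}k=\beta e^{2c}.$$

The first inequality holds for every $c>0$. If $T\to\infty$, Theorem 2.1 now gives $t_{\rm mix}(\varepsilon)=T+O_\varepsilon(1)$, and hence cutoff.

If $T$ is bounded along a subsequence, the first inequality and Theorem 2.1 show that $t_{\rm mix}(1/2)$ is bounded along it. On the other hand, $e^{i\sum_jx_j}$ is an eigenfunction of modulus one with eigenvalue $-\alpha$. So $\mathsf d(x,t)\ge e^{-\alpha t}/2$, and $t_{\rm mix}(\varepsilon)\ge\alpha^{-1}\log(1/(2\varepsilon))$. Taking $\varepsilon$ small shows that there is no cutoff.

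For (2), $a(x,t)^2$ is largest when all particles coincide. It then equals $-\beta N^2\log(1-e^{-2t})$, which tends to $\beta e^{-2c}$ at $t=\log N+c$. ∎

## Appendix: The other classical root systems

We prove Theorem 2.3. Let $r$ be the rank. We use Cartan's classification and the decomposition of $L^2(\mathcal M)$ from [11], and the basic representation theory of the classical groups from [9].

For large $r$, the space $\mathcal M$ is either a group $G$ or a quotient $G/K$, where $G$ is $SU(N)$, $\mathrm{Spin}(N)$ or $Sp(N/2)$. Put $b=1$ in the first case and $b=2$ in the second.

Let $d_\Lambda$ and $c_\Lambda$ be the dimension and Casimir eigenvalue of an irreducible representation $\Lambda$ of $G$, normalized so that $c_\Lambda=1$ on $\mathbb C^N$. The Laplacian acts on the $\Lambda$-component of $L^2(\mathcal M)$ by a fixed multiple of $c_\Lambda$. That component has dimension $d_\Lambda^2$ if $b=1$. If $b=2$, it has dimension $d_\Lambda$ when $\Lambda$ has a $K$-fixed vector, and is zero otherwise.

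The fundamental representations $\varpi$ are of two kinds:

- Exterior powers of order $h\le N/2$, their duals, or their primitive parts. They have $d_\varpi\le\binom Nh$ and $c_\varpi\ge h(1-h/N)$, and there are at most two for each $h$.
- At most two spin representations, with $d_\varpi\le2^{N/2}$ and $c_\varpi=N/8$.

**Lemma A.1.** *For every $A\ge1$, the sum $\sum_\Lambda d_\Lambda(A/N)^{c_\Lambda}$ is bounded as $N\to\infty$.*

*Proof.* If $\Lambda=\sum_\varpi m_\varpi\varpi$, then $\Lambda$ occurs in $\bigotimes_\varpi\mathrm{Sym}^{m_\varpi}(\varpi)$. Dominant weights have nonnegative inner products, so

$$c_\Lambda\ge\sum_\varpi m_\varpi c_\varpi. \tag{A.1}$$

With $z=A/N$ and $N$ large, it follows that

$$\sum_\Lambda d_\Lambda z^{c_\Lambda}\le\prod_\varpi(1-z^{c_\varpi})^{-d_\varpi}\le\exp\Big(2\sum_\varpi d_\varpi z^{c_\varpi}\Big).$$

The spin terms tend to zero. The function $(h/N)\log N-\frac12\log h$ is convex in $h$, and is at most $1$ at $h=1$ and at $h=N/2$. So $N^{h/N}\le e\sqrt h$ in between. A term of order $h$ is therefore at most

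$$\frac{N^h}{h!}A^hN^{-h+h^2/N}\le\Big(\frac{e^2A}{\sqrt h}\Big)^h,$$

which is summable. ∎

**The low spectrum.** Let $|\Lambda|$ be the least order of a mixed tensor power of $\mathbb C^N$ in which $\Lambda$ occurs. For bounded $|\Lambda|$, the formula for the Casimir eigenvalue gives $c_\Lambda=|\Lambda|+O(1/N)$. Conversely, by (A.1), bounded $c_\Lambda$ forces bounded $|\Lambda|$ for large $N$.

If $b=1$, let $V$ be the span of the matrix entries and their conjugates. If $b=2$, Weyl's first fundamental theorem says that the $K$-invariant tensors of order less than $r$ are spanned by permuted products of invariant tensors of order two. These order-two tensors give the constants and the following space $V$ of functions.

| $\mathcal M$ | $V$ |
|---|---|
| $SU(N)/SO(N)$ | $\mathrm{Sym}^2$ and its dual |
| $SU(N)/Sp(N/2)$ | $\bigwedge^2$ and its dual |
| complex Grassmannian | adjoint representation |
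| oriented real Grassmannian | traceless $\mathrm{Sym}^2$ |
| quaternionic Grassmannian | primitive $\bigwedge^2$ |
| $SO(N)/U(N/2)$ | $\bigwedge^2$ |
| $Sp(N/2)/U(N/2)$ | $\mathrm{Sym}^2$ |

Thus, for large $r$, $V$ is the first eigenspace. In every case

$$N^2/3\le D\le2N^2,\qquad\dim G\ge N^2/3,\qquad\dim\mathcal M\ge rN/2.$$

Let $\mathcal P_j$ be the span of products of at most $j$ elements of $V$. For fixed $j$ and large $r$, the facts above show that $\mathcal P_j$ is the sum of the components with $|\Lambda|\le bj$. They also show:

- on $\mathcal P_j\ominus\mathcal P_{j-1}$, the eigenvalues of $-\Delta$ are $j+O(1/N)$;
- on $\mathcal P_j^\perp$, they are at least $j$;
- $\dim\mathcal P_j\le\binom{D+j}j$.

Fix the starting point $o$ and a real orthonormal basis $(e_i)$ of $V$. Put $\phi=D^{-1/2}\sum_ie_i(o)e_i$. By homogeneity, $\|\phi\|_2=1$ and $\phi(o)=\sqrt D$.

The next proof uses concentration of the gradient of an eigenfunction, as in Meckes [15].

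**Lemma A.2.** *Under the uniform measure, the moments of $\phi$ converge to those of a standard normal.*

*Proof.* Let $\Phi(x)=D^{-1/2}\sum_ie_i(x)e_i$. This is an equivariant map into the unit sphere of $V$, and $\phi=\sqrt D\,\langle\Phi(\cdot),\Phi(o)\rangle$.

The metric pulled back by $\Phi$ is invariant and has trace $1$. By irreducibility, $|\Phi'|^2=1/\dim\mathcal M$ along every geodesic of unit speed. Such a geodesic is an orbit of $e^{sX}$, where $X$ is a unit vector of the Lie algebra of $G$ for the inner product that defines the metric.

For this inner product the Casimir eigenvalue on $\mathbb C^N$ is at most $1$. Hence $\operatorname{tr}(-X^2)\le N/\dim G$ on $\mathbb C^N$. Since $V$ consists of tensors of order at most two, $X$ acts on $V$ with norm at most $2(N/\dim G)^{1/2}$. From $\Phi''=X\Phi'$ we get

$$\|\operatorname{Hess}\phi\|_{\rm op}^2\le\frac{4DN}{\dim G\,\dim\mathcal M}\le\frac{48}r .$$

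Let $Q=|\nabla\phi|^2$. Then $\mathbb EQ=1$ and $|\nabla Q|^2\le192\,Q/r$. The Poincaré inequality applied to $Q^{j/2}$ gives, for $j\ge2$,

$$\mathbb EQ^j\le(\mathbb EQ^{j/2})^2+\frac{C_j}r\,\mathbb EQ^{j-1}.$$

By induction and Jensen's inequality, $\mathbb EQ^j\to1$ for every $j$. So $Q\to1$ in every $L^p$ with $p<\infty$.

Integration by parts gives $\mathbb E\phi^{j+1}=j\,\mathbb E(\phi^{j-1}Q)$. With Hölder's inequality, this first shows that all moments of $\phi$ are bounded. It then gives $\mathbb E\phi^{j+1}=j\,\mathbb E\phi^{j-1}+o(1)$, which is the Gaussian recursion. ∎

*Proof of Theorem 2.3.* Let $t=\frac12\log D+c$ and $a=e^{-c}$. Let $h_t$ be the density at time $t$ from $o$. By homogeneity, $\|h_t\|_2^2$ is the trace of $e^{2t\Delta}$.

If $b=1$, this trace is at most $(\sum_\Lambda d_\Lambda e^{-tc_\Lambda})^2$. If $b=2$, it is at most $\sum_\Lambda d_\Lambda e^{-2tc_\Lambda/c_*}$, where $c_*=2+O(1/N)$ is the Casimir eigenvalue of $V$. In both cases Lemma A.1 shows that it is bounded for each fixed $c$.

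Let $\Pi_j$ be the projection on $\mathcal P_j\ominus\mathcal P_{j-1}$. Applying the bound with $c-1$ in place of $c$, we get

$$\Big\|h_t-\sum_{j\le J}\Pi_jh_t\Big\|_2^2\le e^{-2J}\|h_{t-1}\|_2^2\le C_ce^{-2J}. \tag{A.2}$$

Since $t=O(\log N)$, the dimension bound for $\mathcal P_j$ gives

$$\|\Pi_jh_t\|_2^2\le(1+o(1))\binom{D+j}je^{-2jt}=\frac{a^{2j}}{j!}+o(1). \tag{A.3}$$

Let $H_j=\mathrm{He}_j(\phi)\in\mathcal P_j$. By Lemma A.2, $\|H_j\|_2^2\to j!$. Every $f$ in an invariant subspace of dimension $d$ satisfies $|f(o)|\le\sqrt d\,\|f\|_2$. Applying this in $\mathcal P_{j-1}$ gives

$$\Pi_jH_j(o)=H_j(o)+O(D^{(j-1)/2})=(1+o(1))D^{j/2}.$$

Applying it in $\mathcal P_j$ gives

$$\langle\Pi_jh_t,H_j\rangle=(e^{t\Delta}\Pi_jH_j)(o)=e^{-jt}\big(\Pi_jH_j(o)+O(tD^{j/2}/N)\big)\to a^j. \tag{A.4}$$

Expanding the square and using (A.3) and (A.4),

$$\Big\|\Pi_jh_t-\frac{a^j}{j!}H_j\Big\|_2^2\le\frac{a^{2j}}{j!}-\frac{2a^{2j}}{j!}+\frac{a^{2j}}{j!}+o(1)\to0.$$

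With (A.2), this shows

$$\limsup\Big\|h_t-\sum_{j\le J}\frac{a^j}{j!}\mathrm{He}_j(\phi)\Big\|_2\le C_ce^{-J}. \tag{A.5}$$

Use Lemma A.2 and let $J\to\infty$. For a standard normal $Z$ we obtain

$$\tfrac12\|h_t-1\|_1\to\tfrac12\mathbb E\big|e^{aZ-a^2/2}-1\big|=\Psi(a).$$

Finally, $SO(N)$ and the unoriented real Grassmannians are quotients of the spaces above by groups of order two, and the functions in $V$ descend to them. The density on the quotient is the average of $h_t$ over this group. Averaging preserves (A.5), so the same limit holds. ∎
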